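\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\bx}{\mathbf x}
\newcommand{\ff}{\mathbf f}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cX}{\mathcal X}
\newcommand{\AP}{\mathrm{AP}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\title{Quasipolynomial bounds for the configuration $x,\ x+y,\ x+2y,\ x+y^D$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for every $D\ge3$ there is $c>0$ such that a subset of $\{1,\dots,N\}$ with no nontrivial configuration $x,x+y,x+2y,x+y^D$ has size $\ll N\exp(-(\log N)^c)$. By Behrend's construction this is optimal up to the value of $c$. For $D=3$ it improves the bound $N\exp(-(\log\log\log N)^c)$ of Bychawski, G{\l}owacki and Spyrydonov.
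\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For $P_1,\dots,P_m\in\Z[y]$, let $r_{P_1,\dots,P_m}(N)$ be the maximal cardinality of a set $A\subseteq\{1,\dots,N\}$ that avoids all configurations $x,x+P_1(y),\dots,x+P_m(y)$ with $y\ne0$. By the polynomial Szemer\'edi theorem of Bergelson and Leibman \cite{BL}, this quantity is $o(N)$ if the polynomials vanish at zero. Gowers \cite{Gow} asked for a rate. Rates are now known for polynomials of distinct degrees \cite{PP,Pel20,SW}, through the degree-lowering method of Peluse \cite{Pel19}, and for arithmetic progressions with polynomial difference \cite{Pre,AS}.

The configuration $x,x+y,x+2y,x+y^3$ belongs to neither family. Kuca \cite{Kuc} treated it over finite fields. Over the integers the best bound we know of is the recent one of Bychawski, G{\l}owacki and Spyrydonov \cite{BGS},
\[
r_{y,2y,y^3}(N)\ll N\exp\big(-(\log\log\log N)^c\big).
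\]
We remove two of the three logarithms.

\begin{thm}\label{main}
For every integer $D\ge3$ there is $c=c(D)>0$ with the following property. If $A\subseteq\{1,\dots,N\}$ contains no configuration $x,x+y,x+2y,x+y^D$ with $y\ge1$, then
\[
|A|\ll_D N\exp\big(-(\log N)^c\big).
\]
\end{thm}

A set without three-term progressions has no such configuration. Behrend's construction \cite{Beh} therefore gives $r_{y,2y,y^D}(N)\gg N\exp(-C\sqrt{\log N})$, and only the value of $c$ in Theorem \ref{main} can be improved. Our $c$ is small, and the best exponent is unknown even for three-term progressions. We do not treat $D=2$, or polynomials other than monomials.

The proof in \cite{BGS} passes many times to a subprogression, and each time the length drops to about its cube root. Even with increments by a constant factor, such an iteration would save at most a power of $\log N$. We instead run the method of Kelley and Meka \cite{KM,BS} on Bohr sets. We control the nonlinear term by hypercontractivity for global functions \cite{KLLM,KLMa}, a tool that Green and Sawhney \cite{GS} brought to the Furstenberg--S\'ark\"ozy problem.

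We also need a three-dimensional form of the inverse theorem for the last term in \cite{BGS}. Put $\cQ=[M]^2\times[M^D]$ and
\begin{align*}
T(F_0,F_1,F_2,F_3)&=\E_{(b,c,z)\in\cQ}\,\E_{n\in[M]}F_0(b,c,z)F_1(b+n,c,z)F_2(b,c+n,z)F_3(b,c,z+n^D),\\
\|F\|_{\AP}&=\E_{b,c\in[M]}\max_I M^{-D}\Big|\sum_{z\in I}F(b,c,z)\Big|,
\end{align*}
where $I$ runs over the arithmetic progressions in $[2M^D]$.

\begin{thm}[Inverse theorem for $F_3$]\label{inverse}
For $D\ge3$ there is $C=C(D)$ such that the following holds. Let $0<\delta\le1/2$ and $M\ge\delta^{-C}$. If $F_0,\dots,F_3\colon\Z^3\to\mathbb C$ are $1$-bounded and $|T(F_0,F_1,F_2,F_3)|\ge\delta$, then $\|F_3\|_{\AP}\ge\delta^C$.
\end{thm}

Multidimensional inverse theorems of this kind for polynomials of distinct degrees appear in \cite{PPS,KMPWW}.

\subsection{Notation}
The integer $D\ge3$ is fixed. Implied constants, and the constants $C$, depend only on $D$. We write $[M]=\Z\cap[1,M]$, $[\pm M]=\Z\cap[-M,M]$ and $e(t)=e^{2\pi it}$, and $\|t\|$ is the distance from $t$ to $\Z$. A function is $1$-bounded if its modulus is at most $1$. For finitely supported $f$ on $\Z$ we put
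\[
\widehat f(\xi)=\sum_nf(n)e(\xi n),\qquad\Delta_hf(n)=f(n)\overline{f(n+h)},\qquad\|f\|_{U^s}^{2^s}=\sum_{n,h_1,\dots,h_s}\Delta_{h_1}\cdots\Delta_{h_s}f(n).
\]
Norms and Fourier coefficients of a periodic function are averages over a period. Denominators of frequencies are taken in lowest terms.

Measures on $\Z$ are finitely supported. For a probability measure $\gamma$ we write $\E_{u\sim\gamma}$ for the average with respect to $\gamma$, and $\gamma|E$ for $\gamma$ conditioned on $E$. The laws of $x+u$ and $u/2$ are denoted by $x+\gamma$ and $\frac12\cdot\gamma$. An integer $t$ is an \emph{$\eta$-period} of $\gamma$ if $\|\gamma(\cdot+t)-\gamma\|_{\ell^1}\le\eta$. In that case $\|\sqrt{\gamma(\cdot+t)}-\sqrt\gamma\|_{\ell^2}\le\sqrt\eta$ and $|\widehat\gamma(\xi)|\,|e(\xi t)-1|\le\eta$. Inequalities between self-adjoint operators refer to their quadratic forms.

\subsection{Outline of the argument}
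Let $A$ have density about $e^{-L}$. We have to find a configuration once $\log N\ge L^{O(1)}$.

\subsubsection{Inverse theorem for the last term}
Suppose that $y$ runs over multiples of $q$. Theorem \ref{inverse} lets us replace the last function by its major arc part on each class modulo $q^D$. It matters that the modulus is $q^D$. A higher power of $q$, as in \cite{BGS}, would make our moduli grow too quickly.

\subsubsection{Density increment}
We take $y$ in a Bohr set inside $W^m\Z$, where $W$ is squarefree. The last term is congruent to $x$ modulo $W^{Dm}$. We therefore cut the Bohr set into fibres modulo $W^{Dm}$, and increase a high moment of the densities of $A$ on these fibres. One step adds only $L^{O(1)}$ to $m$ and to $\log W$. At the end, a weighted copy of $A$ is spread in the sense of Kelley and Meka, and so is the family of its fibres. Simultaneously spread families were used for skew corners in \cite{JLO,Mil}.

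\subsubsection{Counting}
The Kelley--Meka argument gives the main term. The difficulty lies with the frequencies $a/\ell$ of the last function for which $\ell$ is coprime to $W$ and $L^{O(1)}<\ell<e^{L}$. We cannot make $y$ divisible by all these $\ell$, and the saving from the inverse theorem does not make up for the sparsity of $A$. We show that the denominators $\ell\asymp X$ contribute $O(X^{-c})$ times the main term. For a single denominator this follows from a bound on cubes of Fourier coefficients. For many denominators, each of small weight, it follows from sifting and hypercontractivity.

\subsubsection{Conclusion}
An entropy argument selects $m$ so that the remaining major arcs, which come from the primes dividing $W$ and from the real place, have little effect. Selecting a scale in this way goes back to Bourgain \cite{Bou}.

\section{Results regarding box norms and exponential sums}

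For a function $\phi$ on a product of $m\in\{2,3\}$ probability spaces, let
\[
\|\phi\|_\Box^{2^m}=\E\prod_{\omega\in\{0,1\}^m}\mathcal C^{|\omega|}\phi(x_1^{\omega_1},\dots,x_m^{\omega_m}),
\]
where $\mathcal C$ is conjugation. This seminorm is at most $\|\phi\|_{2^m}$ and satisfies the Gowers--Cauchy--Schwarz inequality. It bounds the correlation of $\phi$ with any product of $1$-bounded functions each of which omits a variable. For $m=2$ it bounds the norm of the integral operator with kernel $\phi$.

In Sections 2--4 we assume $0<\delta\le1/2$ and $M\ge\delta^{-C}$ with $C$ large. We write $X\gtrsim Y$ or $Y\lesssim X$ for $X\ge\delta^{O(1)}Y$, and put $\cQ'=[2M]^2\times[2M^D]$.

\begin{lem}[{\cite[Proposition 4.3 and Lemma 4.5]{GT}}]\label{weyl}
Let $p(n)=\sum_{j\le D}\theta_jn^j$ be a real polynomial.
\begin{enumerate}
\item[(i)] If $|\sum_{n\in I}e(p(n))|\ge\delta M$ for an interval $I\subseteq[\pm M]$, then there is a positive integer $\ell\lesssim1$ with $\|\ell\theta_j\|\lesssim M^{-j}$ for $1\le j\le D$.
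\item[(ii)] If $\|p(n)\|\le\vartheta\le\delta^C$ for at least $\delta M$ integers $n\in[\pm M]$, then there is a positive integer $\ell\lesssim1$ with $\|\ell\theta_j\|\lesssim\vartheta M^{-j}$ for $1\le j\le D$.
\end{enumerate}
\end{lem}

\begin{thm}[Kravitz, Kuca and Leng]\label{kkl}
There is an integer $s=s(D)\ge2$ such that, for $1$-bounded functions supported on $\cQ'$, the bound $|T(F_0,\dots,F_3)|\ge\delta$ implies
\[
\sum_{b,c}\|F_3(b,c,\cdot)\|_{U^s}^{2^s}\gtrsim M^{2+D(s+1)}.
\]
\end{thm}

This is \cite[Theorem 1.6]{KKL} for the polynomials $ne_1,ne_2,n^De_3$, for which all the directions controlling $F_3$ equal $e_3\cdot[\pm M^D]$. That theorem is stated on a cube. To apply it, restrict $F_0$ to $\cQ$ and tile $[2M^D]^3$ by translates of $\cQ'$.

\begin{lem}[{\cite[Lemmas 6.3 and 6.4]{PP}}]\label{ddi}
Let $G=\E_{n\in[M]}G_n$, where the $G_n$ are $1$-bounded and supported on a common interval of length $Z$. Let $\phi\colon\Z^s\to\T$, and let $\mathcal H\subseteq\Z^s$ be finite.
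\begin{enumerate}
\item[(i)] With $\phi(h^0;h^1)=\sum_{\omega\in\{0,1\}^s}(-1)^{|\omega|}\phi(h_1^{\omega_1},\dots,h_s^{\omega_s})$, we have
\begin{multline*}
\Big(Z^{-s-1}\sum_{h\in\mathcal H}\big|\widehat{\Delta_hG}(\phi(h))\big|\Big)^{2^s}\\
\ll_sZ^{-2s-1}\sum_{h^0,h^1\in\mathcal H}\Big|\sum_z\E_{n\in[M]}\Delta_{h^0-h^1}G_n(z)e(\phi(h^0;h^1)z)\Big|.
\end{multline*}
\item[(ii)] If $\phi$ is a sum of functions each of which omits one of the $s$ variables, then
\[
Z^{-s-1}\sum_h\big|\widehat{\Delta_hG}(\phi(h))\big|\ll_s\Big(Z^{-s-2}\|G\|_{U^{s+1}}^{2^{s+1}}\Big)^{2^{-s-1}}.
\]
\end{enumerate}
\end{lem}

\section{Degree lowering}

We call $\alpha\in\T$ \emph{major} if $\|\ell\alpha\|\lesssim M^{-D}$ for some positive integer $\ell\lesssim1$. In the next lemma the frequency may depend on the base point. This is where $D\ge3$ is needed.

\begin{lem}\label{variable}
Let $\cX\subseteq[M]^2$ and $\alpha\colon\cX\to\T$, and let $F_1,F_2$ be $1$-bounded functions on $\Z^2$. If
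\[
\sum_{(b,c)\in\cX}\Big|\sum_{n\in[M]}F_1(b+n,c)F_2(b,c+n)e(\alpha(b,c)n^D)\Big|\ge\delta M^3,
\]
then some value of $\alpha$ is major.
\end{lem}

\begin{proof}
Remove the absolute values by inserting unimodular coefficients, and put $a=b+c+n$. For fixed $a$, the factor $F_1$ depends only on $c$, and the factor $F_2$ only on $b$. Bound the sum by the box norm in $(b,c)$ and apply H\"older's inequality in $a$. We obtain $\gtrsim M^4$ quadruples $(b,c,h,k)$ for which the four values $\alpha_\omega=\alpha(b+\omega_1h,c+\omega_2k)$ are defined and the polynomial
\[
\sum_{\omega\in\{0,1\}^2}(-1)^{|\omega|}\alpha_\omega(n-s_\omega)^D,\qquad s_\omega=\omega_1h+\omega_2k,
\]
has an exponential sum of size $\gtrsim M$ over a subinterval of $[M]$. Apply Lemma \ref{weyl}(i) to the three top coefficients. After pigeonholing, a single $\ell\lesssim1$ satisfies
\[
\Big\|\ell\sum_\omega(-1)^{|\omega|}\alpha_\omega s_\omega^j\Big\|\lesssim M^{j-D}\qquad(j=0,1,2)
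\]
for $\gtrsim M^4$ quadruples. We combine these relations using the coefficients of the polynomial $(s-k)(s-h-k)$. This eliminates $\alpha_{01}$ and $\alpha_{11}$ and leaves
\[
\big\|\ell k^2(\alpha_{00}-\alpha_{10})+\ell kh(\alpha_{00}+\alpha_{10})\big\|\lesssim M^{2-D}.
\]
Neither $\alpha_{00}$ nor $\alpha_{10}$ depends on $k$. So Lemma \ref{weyl}(ii) and pigeonholing give $\ell'\lesssim1$ such that
\[
\|\ell'(\alpha_{00}-\alpha_{10})\|\lesssim M^{-D},\qquad\|\ell'h(\alpha_{00}+\alpha_{10})\|\lesssim M^{1-D}
\]
for $\gtrsim M^3$ triples $(b,c,h)$. For these triples $\|2\ell'h\alpha(b,c)\|\lesssim M^{1-D}$. Another application of Lemma \ref{weyl}(ii), in the variable $h$, finishes the proof.
\end{proof}

\begin{prop}[Degree lowering]\label{lowering}
Let $F_0,\dots,F_3$ be $1$-bounded, with $F_2$ supported on $\cQ'$, and suppose that $|T(F_0,\dots,F_3)|\ge\delta$. Then there is $\theta\in\T$ with
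\[
\sum_{(b,c,z)\in\cQ}\Big|\sum_{n\in\Z}e(\theta n)F_1(b+n,c,z)F_2(b,c+n,z)\Big|\gtrsim M^{D+3}.
\]
\end{prop}

\begin{proof}
We may assume that $F_0$ is supported on $\cQ$. Put $Z=M^D$, and for $\bx=(b,c)$ define the dual function
\[
G_\bx(z)=\E_{n\in[M]}F_0(b,c,z-n^D)F_1(b+n,c,z-n^D)F_2(b,c+n,z-n^D).
\]
By Cauchy--Schwarz, $T(F_0,F_1,F_2,\overline G)\gtrsim1$. Theorem \ref{kkl} gives
\begin{equation}\label{Us}
\sum_\bx\|G_\bx\|_{U^s}^{2^s}\gtrsim M^2Z^{s+1}.
\end{equation}

Suppose that \eqref{Us} holds for some $s\ge2$. By the $U^2$ inverse theorem, for $\gtrsim M^2$ points $\bx$ there are a function $\phi_\bx$ and a set $\mathcal H_\bx\subseteq[\pm2Z]^{s-2}$ of size $\gtrsim Z^{s-2}$ with
\begin{equation}\label{phases}
\big|\widehat{\Delta_hG_\bx}(\phi_\bx(h))\big|\gtrsim Z\qquad(h\in\mathcal H_\bx).
\end{equation}
Apply Lemma \ref{ddi}(i), which is trivial when $s=2$, and replace $z$ by $z+n^D$. Writing $\Delta$ for $\Delta_{h^0-h^1}$ in the last variable, we get
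\[
\sum_{z\in[Z]}\sum_\bx\sum_{h^0,h^1\in\mathcal H_\bx}\Big|\sum_{n\in[M]}\Delta F_1(b+n,c,z)\,\Delta F_2(b,c+n,z)\,e(\phi_\bx(h^0;h^1)n^D)\Big|\gtrsim M^3Z^{2s-3}.
\]
By Lemma \ref{variable}, applied for each $(z,h^0,h^1)$, the terms for which $\phi_\bx(h^0;h^1)$ is not major contribute at most half of this. The major frequencies are covered by $\lesssim1$ arcs of length $\delta^C/Z$. Hence one such arc, with a major centre $\alpha$, contains $\phi_\bx(h^0;h^1)$ for $\gtrsim M^2Z^{2s-4}$ triples $(\bx,h^0,h^1)$.

If $s\ge3$, fix a popular $h^1$ for each popular $\bx$. For $\gtrsim Z^{s-2}$ points $h^0\in\mathcal H_\bx$, the value $\phi_\bx(h^0)$ is then within $\delta^C/Z$ of a sum of functions each omitting a coordinate of $h^0$. So \eqref{phases} and Lemma \ref{ddi}(ii) give \eqref{Us} with $s-1$ in place of $s$.

We may therefore take $s=2$, and then the argument above gives
\[
\sum_{(b,c,z)\in\cQ}\Big|\sum_{n\in[M]}e(\alpha n^D)F_1(b+n,c,z)F_2(b,c+n,z)\Big|\gtrsim M^{D+3}.
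\]
Here $\|\ell\alpha\|\lesssim M^{-D}$ with $\ell\lesssim1$. Convolve $1_{[M]}(n)e(\alpha n^D)$ with the uniform measure on $\ell\cdot[\delta^{C'}M]$. For large $C'$ this changes it by at most $\delta^CM$ in $\ell^1$. By Cauchy--Schwarz and Parseval, the Fourier transform of the result has $L^1$ norm $\lesssim1$. Fourier inversion now gives $\theta$.
\end{proof}

\section{Inverse theorem for $F_3$}

As in \cite{BGS}, we reach the last function by first replacing the others with structured ones.

\begin{proof}[Proof of Theorem \ref{inverse}]
Take $F_0$ supported on $\cQ$ and the other functions supported on $\cQ'$. Write $T(F_0,F,F_2,F_3)=|\cQ|^{-1}\sum F\,G_1$, where $G_1$ is $1$-bounded. By Cauchy--Schwarz, Proposition \ref{lowering} applies with $\overline{G_1}$ in place of $F_1$. Fixing a popular $b$ in its conclusion gives
\[
\sum_{c,z}\Big|\sum_{b'}\overline{G_1(b',c,z)}\,e(\theta(b'+c))F_2(b,b'+c-b,z)\Big|\gtrsim M^{D+2}.
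\]
So $G_1(b',c,z)$ has correlation $\gtrsim|\cQ|$ with a product $u(c,z)v(b'+c,z)$ of $1$-bounded functions. Put this product in place of $F_1$, and absorb $u$ into $F_0$ and $v$ into $F_2$. We get $|T(F_0',1,F_2',F_3)|\gtrsim1$ with $F_0',F_2'$ $1$-bounded.

Repeat the argument for the function in position $2$. As the function in position $1$ is now constant, Proposition \ref{lowering} lets us replace $F_2'(b,c',z)$ by a function $u'(b,z)e(\theta'c')$. Thus
\[
\big|\E_{(b,c,z)\in\cQ}F_0''(b,c,z)\,\E_{n\in[M]}e(\theta'n)F_3(b,c,z+n^D)\big|\gtrsim1
\]
with $F_0''$ $1$-bounded. Take Fourier transforms in $z$. By Lemma \ref{weyl}(i) and Parseval we may discard the frequencies that are not major. The major ones have measure $\lesssim M^{-D}$, so
\[
\E_{b,c}\sup_{\xi\text{ major}}\Big|\sum_zF_3(b,c,z)e(\xi z)\Big|\gtrsim M^D.
\]
Splitting into residue classes and summing by parts gives $\|F_3\|_{\AP}\gtrsim1$.
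\end{proof}

For a real function $h$ of period $\ell$, let $[h]$ be the box norm on $(\Z/\ell\Z)^3$ of
\[
(y,u,v)\mapsto h\big(2u-v+(y+v-u)^D\big).
\]
Shifting $u$ and $v$ together shows that $[h]$ is invariant under translations of $h$, and that $[h]\le\|h\|_8$.

\begin{cor}\label{cor}
There are an even integer $s_0\ge8$ and $c_0\in(0,1)$, depending only on $D$, such that the following hold for $Y\ge1$.
\begin{enumerate}
\item[(i)] Let $F_0,F_1,F_2$ be $1$-bounded and let $M\ge Y$. If $\E_{[M]^2\times[2M^D]}|F_3|^{s_0}\le1$ and $\|F_3\|_{\AP}\le1/Y$, then $|T(F_0,\dots,F_3)|\ll Y^{-c_0}$.
\item[(ii)] Let $h$ be periodic with $\|h\|_{s_0}\le1$. If its Fourier coefficients at frequencies of denominator at most $Y$ have modulus at most $1/Y$, then $[h]\ll Y^{-c_0}$.
\item[(iii)] Let $\ell$ be odd, let $|h|\le1$, and suppose that all frequencies of $h$ have denominator $\ell$. Then for all $x,y\in\Z$ and all functions $\chi_0,\chi_1,\chi_2$ on $\Z/\ell\Z$,
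\[
\big|\E_{a,b\in\Z/\ell\Z}\chi_0(a)\chi_1(a+b)\chi_2(a+2b)h(x+a+(y+b)^D)\big|\ll\ell^{-c_0}\prod_j\|\chi_j\|_2.
\]
\end{enumerate}
\end{cor}

\begin{proof}
Define $K$ by $K^{s_0/8-1}=Y$. Truncating a function of $L^{s_0}$ norm at most $1$ at height $K$ changes it by at most $1/Y$ in $L^8$. Theorem \ref{inverse} then gives $|T|\ll KY^{-1/C}$ in (i), which suffices if $s_0$ is large.

For (ii), let $h'$ be the truncation divided by $K$, and put $F_3(b,c,z)=h'(b+2c+z)$. Expand $[h'(\cdot+z)]^8$, fix the second copy of each variable, and substitute $(b,c,n)=(-v,u,y+v-u)$. Doing this for each $z$ gives $1$-bounded functions with $T(F_0,\dots,F_3)\ge[h']^8$ whenever $M$ is a multiple of the period. For large $M$ we have $\|F_3\|_{\AP}\ll1/Y$. Indeed, the hypothesis covers progressions of difference at most $Y$, and the other progressions are short. Hence $[h]\ll KY^{-1/(8C)}$.

For (iii), normalise $\|\chi_j\|_2=1$. Truncating $\chi_j$ at height $K'$ changes it by at most $1/K'$ in $L^1$, and so changes the average by at most $1/K'$. After truncation, the substitution $a=2u-v$, $b=y'+v-u$ bounds the average by $K'^3[h]$. Now use (ii), optimise $K'$ and decrease $c_0$.
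\end{proof}

\section{A level-$d$ inequality}

A function on a finite product of probability spaces has \emph{degree at most $d$} if it is a sum of functions of at most $d$ coordinates. We write $\psi(z_U,\cdot)$ for the function obtained by fixing the coordinates in a set $U$. The next lemma is a crude form of global hypercontractivity \cite{KLLM}. Its proof is the Gaussian comparison of \cite{KLMa}.

\begin{lem}\label{hyper}
Let $\psi$ be a real function of degree at most $d$ on a product of finite probability spaces. For even $m\ge2$,
\[
\|\psi\|_m\le m^{O(d)}B,\qquad\text{where }B=\max_{|U|\le d}\max_{z_U}\|\psi(z_U,\cdot)\|_2.
\]
\end{lem}

\begin{proof}
For a function $F$ of one coordinate, let $\nabla F=F-\E F$ and $SF=\E F+\nabla F/m$. Let $GF$ be obtained by expanding $F$ in an orthonormal basis containing $1$, and replacing the other basis vectors by independent standard Gaussians. With $a=\E F$, the binomial theorem gives
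\[
\E(SF)^m\le a^m+a^{m-2}\E(\nabla F)^2+\E(\nabla F)^m\le\E(GF)^m+\E(\nabla F)^m.
\]
Let $\phi$ be the preimage of $\psi$ under the tensor power of $S$. Applying the inequality in each coordinate, and then Gaussian hypercontractivity, we get
\[
\|\psi\|_m^m\le\sum_{|U|\le d}\|G_{U^c}\nabla_U\phi\|_m^m\le m^{O(dm)}\sum_{|U|\le d}\E_{z_U}\|\nabla_U\psi(z_U,\cdot)\|_2^m.
\]
Finally, $\|\nabla_U\psi(z_U,\cdot)\|_2\le2^dB$ and $\sum_U\|\nabla_U\psi\|_2^2\le2^dB^2$.
\end{proof}

Let $W$ be squarefree and divisible by every prime up to $P$. A positive integer is \emph{free} if it is coprime to $W$. By the Chinese remainder theorem, a function with a free period lives on a product space whose coordinates are indexed by free primes. For a measure $\nu$ on $\Z$ and a set $\mathcal L$ of free integers, put
\[
\nu_\ell(z)=\sum_{a\in(\Z/\ell\Z)^\times}\widehat\nu(-a/\ell)e(az/\ell),\qquad\nu_{\mathcal L}=\sum_{\ell\in\mathcal L}\nu_\ell.
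\]
We write $\nu_{\le X}$ when $\mathcal L$ consists of all free $\ell\le X$. The following is a variant of the arithmetic level-$d$ inequality of \cite{GS}.

\begin{lem}\label{level}
Let $\Lambda\ge2$ be even, $X\ge P$, $K\ge1$ and $d=\lceil\log X/\log P\rceil$. Let $\tau$ be the uniform probability measure on a progression of length at least $X^{4\Lambda}$ whose difference divides a power of $W$. Suppose that $0\le\nu\le e^\Lambda\tau$, and that $\ell\,\nu(a+\ell\Z)\le K$ for all $a$ and all free $\ell\le X$. Then
\[
\|\nu_{\mathcal L}(z_U,\cdot)\|_\Lambda\le K\Lambda^{O(d)}
\]
for every set $\mathcal L\subseteq[X]$ of free integers, every set $U$ of at most $4d$ free primes and every $z_U$.
\end{lem}

\begin{proof}
For free $u\le X$ let $\nu^{a,u}=u\,\nu1_{a+u\Z}$. Let $\psi^{a,u}$ be the sum of $(\nu^{a,u})_t$ over the free $t\le X/u$ coprime to $u$, and put $B=\max_{a,u}\|\psi^{a,u}\|_2$.

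Suppose that $|U|\le5d$. Write each $\ell\in\mathcal L$ as $ut$, where $u$ is composed of primes in $U$ and $t$ of primes outside $U$. A free integer up to $X$ has at most $d$ prime factors, so there are at most $2^{6d}$ choices of $u$. By the divisor formula for Ramanujan sums, $\nu_{ut}(z_U,\cdot)$ is a sum of the functions $(\nu^{z,u'})_t$ over $u'\mid u$, with coefficients in $\{0,\pm1\}$ that do not depend on $t$. Orthogonality in $t$ gives $\|\nu_{\mathcal L}(z_U,\cdot)\|_2\le2^{7d}B$. The same argument applies to $\psi^{a,u}$. By Lemma \ref{hyper}, it is enough to prove $B\le K\Lambda^{O(d)}$, and we know that $\|\psi^{a,u}\|_\Lambda\le\Lambda^{O(d)}B$.

Let $\psi=\psi^{a,u}$ attain $B$. The frequencies of $\psi^\Lambda$ have denominators at most $X^\Lambda$ and coprime to $uW$. The sum of the moduli of its coefficients is at most $(X\|\psi\|_2)^\Lambda$. Summing geometric series, we get $\int\psi^\Lambda\,d\tau^{a,u}\le3\|\psi\|_\Lambda^\Lambda$. H\"older's inequality now gives
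\[
B^2=\int\psi\,d\nu^{a,u}\le K\Big(e^\Lambda\int\psi^\Lambda\,d\tau^{a,u}\Big)^{1/\Lambda}\le K\Lambda^{O(d)}B.\qedhere
\]
\end{proof}

\section{Bohr measures and sifting}

Let $\Theta\subset\R$ be finite, $0<\rho\le1/2$ and $M\ge q$. The \emph{Bohr measure} $B(\Theta,\rho,q,M)$ is the probability measure proportional to
\[
\widetilde B(n)=1_{q\mid n}\Big(1-\frac{|n|}M\Big)_+\prod_{\theta\in\Theta}\Big(1-\frac{\|n\theta\|}\rho\Big)_+.
\]
We call $q$ its \emph{modulus}, $M$ its \emph{length}, $q\Z\cap[-M,M]$ its \emph{ambient progression}, and $\Delta=\frac qM\sum_n\widetilde B(n)$ its \emph{density}. Each factor is positive definite, so $\widetilde B$ is an average of characters $e(\xi n)$.

\begin{lem}\label{bohr}
Let $d=|\Theta|+1$.
\begin{enumerate}
\item[(i)] We have $(\rho/C)^d\le\Delta\le3$.
\item[(ii)] If $q\mid t$, $|t|\le\vartheta M$ and $\|t\theta\|\le\vartheta\rho$ for all $\theta\in\Theta$, then $t$ is a $C^d\vartheta$-period.
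\item[(iii)] Let $q\mid q'$ and $q'\le M'\le M$, and let $\Delta'$ be the density of $B(\Theta,\rho,q',M')$. The intersection of a class modulo $q'$ with an interval of length $M'$ has measure at most $2\frac{\Delta'}{\Delta}\frac{qM'}{q'M}$ under $B(\Theta,\rho,q,M)$. In particular, $\Delta\le6\Delta'$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $E$ be the set on which every factor of $\widetilde B$ is at least $1/2$. The pigeonhole principle gives $|E|\ge(\rho/C)^dM/q$ and $|\supp\widetilde B|\le C^d|E|$. This proves (i). It also proves (ii), since translating by $t$ changes each factor by at most $\vartheta$.

For (iii), let $\chi(n)=1_{q'\mid n}(1-|n|/M')_+$. The indicator of the intersection is bounded by a sum of two translates of $\chi$. By positive definiteness, $\sum_n\widetilde B(n)\chi(n-n_0)\le\sum_n\widetilde B(n)\chi(n)=\Delta'M'/q'$. Finally, the support is covered by at most $3q'M/(qM')$ such intersections.
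\end{proof}

The next lemma combines the sifting of Kelley and Meka \cite{KM} with the almost-periodicity method of Croot and Sisask \cite{CS} and Chang's lemma \cite{Cha}, localised as in \cite{SS,BS}. We prove the form that we need.

\begin{lem}\label{sift}
Let $0<\eps\le1/10$, let $R$ be an integer that is large in terms of $\eps$, and let $\eta\le e^{-R^{15}}$. Let $\pi,\gamma_1,\gamma_2,\gamma_3$ be probability measures, each supported on $\eta$-periods of all the earlier ones. Let $\mathcal U$ be the set of signed sums of at most $3R^3$ points from the supports of $\gamma_1,\gamma_2,\gamma_3$. Let
\[
\psi(u)=\E_{v\sim\pi}a(v)b(v+u),\qquad a,b\colon\Z\to[0,e^R].
\]
Then there is $\Theta'\subset\R$ with $|\Theta'|\le R^{13}$ such that
\[
\|\psi\|_{L^R(\gamma_1)}\le(1+\eps)\max_{u\in\mathcal U}\E_{t\sim\gamma'}\psi(u+t)+e^{-R}
\]
whenever $\gamma'$ is a probability measure supported on common $\eta$-periods $t$ of $\gamma_1,\gamma_3$ that satisfy $\|t\theta\|\le\eta$ for all $\theta\in\Theta'$.
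\end{lem}

\begin{proof}
Divide $a$ and $b$ by $e^R$. We may then assume that $\lambda:=\|\psi\|_{L^R(\gamma_1)}\ge e^{-3R}$. Let $S=\{\psi\ge(1-\eps/4)\lambda\}$.

\emph{Sifting.} For $u_1\sim\gamma_1$ and $u_2\sim\gamma_2$ we have
\[
\E\,\psi(u_1+u_2)^R\big(\eps/4-1_{S^c}(u_1+u_2)\big)\ge\eps\lambda^R/5.
\]
Replace $\psi(u_1+u_2)$ by $\E_va(v-u_1)b(v+u_2)$, which differs from it by at most $\eta$. Expand the power and fix $v_1,\dots,v_R$. This gives $a_1,a_2\colon\Z\to[0,1]$ with
\[
\E\,a_1(u_1)a_2(u_2)\big(\eps/4-1_{S^c}(u_1+u_2)\big)\ge e^{-p},\qquad p=4R^2.
\]
The probability measures $\nu_j$ proportional to $a_j\gamma_j$ satisfy $\nu_j\le e^p\gamma_j$ and $\nu_1*\nu_2(S)\ge1-\eps/4$.

\emph{Sampling.} Let $\phi(x)=\E_{u\sim\nu_2}1_S(x+u)$ and $n=R^{10}$. Call $\vec u\in\Z^n$ good if
\[
\Big\|\frac1n\sum_j1_S(\cdot+u_j)-\phi\Big\|_{L^p(\gamma_1)}\le CR^{-4}.
\]
By Hoeffding's inequality, the good tuples have $\nu_2^n$-measure at least $1/2$. So they have $\gamma_2^n$-measure at least $e^{-5R^{12}}$. By averaging, there is $\vec u$ for which the set $E$ of $t$ with $\vec u+(t,\dots,t)$ good has $\gamma_3(E)\ge e^{-6R^{12}}$. For $t,t'\in E\cap\supp\gamma_3$ we get $\|\phi(\cdot+t-t')-\phi\|_{L^p(\gamma_1)}\ll R^{-4}$. Let $\zeta$ be the law of a sum of $R^3$ independent copies of $t-t'$, where $t,t'\sim\gamma_3|E$. The triangle and H\"older inequalities give
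\[
\nu_1*\nu_2*\zeta(S)\ge1-\eps/3.
\]

\emph{The spectrum.} Let $\Sigma$ be the set where the Fourier transform of $\gamma_3|E$ has modulus at least $1/2$, and let $n_0=R^{13}$. Choose $\theta_1,\theta_2,\ldots\in\Sigma$ for as long as possible, subject to $|\widehat{\gamma_3}|\le3^{-n_0}$ at all their nontrivial $\{0,\pm1\}$-combinations. Suppose that we reach $\theta_{n_0}$. For suitable unimodular $\omega_j$, Jensen's inequality and the bound $e^{x/2}\le\cosh\frac12+x\sinh\frac12$ on $[-1,1]$ give
\[
e^{n_0/4}\le\E_{t\sim\gamma_3|E}\exp\Big(\frac12\sum_{j\le n_0}\operatorname{Re}\omega_je(\theta_jt)\Big)\le2e^{6R^{12}+n_0/8},
\]
which is false. So the process ends with a set $\Theta'$ of fewer than $n_0$ frequencies. Each $\xi\in\Sigma$ differs from a $\{0,\pm1\}$-combination of them by a frequency at which $|\widehat{\gamma_3}|>3^{-n_0}$. For $t\in\supp\gamma'$ it follows that $|e(\xi t)-1|\ll3^{n_0}\eta$ on $\Sigma$. Hence $\zeta_t=\zeta(\cdot-t)-\zeta$ satisfies $\|\widehat{\zeta_t}\|_\infty\le e^{-R^3}$.

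Write $\nu_1=\chi\sqrt{\gamma_1}$ with $\|\chi\|_{\ell^2}\le e^{p/2}$. The support of $\zeta_t$ consists of $3R^3\eta$-periods of $\gamma_1$, so
\[
\|\nu_1*\zeta_t\|_{\ell^1}\le\|\sqrt{\gamma_1}\,(\chi*\zeta_t)\|_{\ell^1}+2e^{p/2}(3R^3\eta)^{1/2}\le2e^{p/2-R^3}.
\]
Thus $\nu_1*\nu_2*\zeta*\gamma'(S)\ge1-\eps/2$. Some $u\in\mathcal U$ therefore has $\E_{t\sim\gamma'}\psi(u+t)\ge(1-3\eps/4)\lambda$, which suffices.
\end{proof}

\section{Density increment}

We now fix the parameters for the rest of the paper. Let $\eps,\kappa>0$ be small in terms of $D$. Let $C_0$ be a large integer in terms of $D$ and $\kappa$, and let $L$ be an even integer that is large in terms of all of these. Put
\begin{gather*}
k=L^3,\quad r=L^4,\quad R=L^{20},\quad\Lambda=R^{57},\quad J=\Lambda^3,\quad P=\Lambda^{C_0},\\
\eta=2^{-R^{20}},\quad\rho=\eta^2,\quad X_1=e^{L^5},\quad X_2=e^{R^{37}},\quad Q=e^{\Lambda^2},\quad M_0=2^{P^2}.
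\end{gather*}
The choice of $C_0$ ensures that, for $Y\ge P$, each factor $\Lambda^{O(\log Y/\log P)}$ below is at most $Y^\kappa$. We assume that
\begin{equation}\label{assume}
N\ge M_0^{D+1},\qquad A\subseteq[N],\qquad|A|\ge8e^{-L}N.
\end{equation}
A quantity is \emph{negligible} if it is $O(e^{-R/C})$, and $\approx$ denotes equality up to a negligible error. Negligible quantities stay negligible after multiplication by $e^{O(L^{10})}$.

Define the Bohr measure of \emph{depth} $i$ and \emph{exponent} $m$ by
\[
B_i(\Theta,W,m)=B\big(4^{-i}\Theta,\ \rho^i,\ 4^iW^m,\ \rho^i2^{-m}M_0\big).
\]
We will always have $|\Theta|\le R^{14}$, $1\le i\le R^{18}$, $m\le\Lambda^7$ and $\log W\le3P$. So all moduli are at most $M_0^{1/100}$, and all lengths are at least $M_0^{99/100}$. Lemma \ref{bohr} gives two facts.
\begin{enumerate}
\item[(B1)] Let $i'>i$, $\Theta'\supseteq\Theta$, $W\mid W'$ and $m'\ge m$. If $t\in\supp B_{i'}(\Theta',W',m')$, then $t/4$, $t/2$, $t$ and $2t$ are $\eta^{i'-i}$-periods of $B_i(\Theta,W,m)$.
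\item[(B2)] A measure of depth at most $R$ is at most $e^{R^{36}}$ times the uniform measure on its ambient progression. That progression does not depend on $\Theta$.
\end{enumerate}

Let $W_0=\prod_{p\le P}p$ and $0\le j\le L^5$. A pair $(W,m)$ is \emph{$j$-admissible} if $W$ is a squarefree multiple of $W_0$ with $W\le e^{jR^{54}}W_0$, and $0\le m\le j\Lambda^6$. Let $\cX_j(W,m)$ be the set of $x$ for which some $\Theta$ with $|\Theta|\le jR^{13}$ satisfies
\begin{equation}\label{potential}
\Big(\big(1_A*B_{20j+2}(\Theta,W,Dm)\big)^k*B_{20j+1}(\Theta,W,m)\Big)(x)\ge\lambda_j:=(1+\eps)^j(2e^{-L})^k.
\end{equation}
Averaging and Jensen's inequality give $|\cX_0(W_0,0)|\ge4e^{-L}N$. For $j=L^5$ these sets are empty, since $\lambda_j>1$. Fix the largest $j$ for which some $j$-admissible pair $(W_*,m_*)$ satisfies
\[
|\cX_j(W_*,m_*)|\ge e^{-(j+1)R^{55}}N.
\]
Put $i=20j+1$ and $\lambda=\lambda_j$. For each $x$ in this set, fix a set $\Theta_x$ as in \eqref{potential}.

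We first add to $W_*$ the primes at which the Bohr measures fail to equidistribute.

\begin{lem}\label{equi}
For each $\Theta$ with $|\Theta|\le R^{14}$ there is a squarefree multiple $W\le e^{R^{54}}W_*$ of $W_*$ with the following property. Every $B_{i'}(\Theta,W,m)$ with $i'\le R^{18}$ and $m\le\Lambda^7$ is within $X_2^{-100}$ of uniform, in total variation, modulo each $\ell\le X_2^{10}$ coprime to $W$.
\end{lem}

\begin{proof}
Call $n$ small if $|n|\le M_0^{1/2}$ and $\|n\theta\|\le e^{-R^{39}}$ for all $\theta\in\Theta$. Put $K=\lceil e^{R^{39}}\rceil^{|\Theta|}\le e^{R^{54}}$. Given $p_1,\dots,p_{a-1}$, let $n_a=(W_*p_1\cdots p_{a-1})^{\Lambda^7}$. If possible, choose a prime $p_a\nmid n_a$ that divides every small multiple of $n_a$.

Suppose that the product $p_1\cdots p_b$ exceeds $K$, and take the least such $b$. Consider the sums $\sum_{a\le b}t_an_a$ with $0\le t_a<\min(p_a,K+1)$. By the pigeonhole principle, two different tuples give sums whose difference is small. Let $a$ be the first index where the tuples differ. The difference is a multiple of $n_a$ and is not divisible by $p_a$, a contradiction. So the process ends, and we take $W=W_*\prod_ap_a\le KW_*$.

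Now let $\xi$ have denominator $\ell'>1$ dividing $\ell$, and let $p\mid\ell'$. There is a small multiple $n$ of $W^{\Lambda^7}$ with $p\nmid n$. By Lemma \ref{bohr}(ii), $t=4^{R^{18}}n$ is an $e^{-R^{39}/2}$-period of each of our measures. Also $|e(\xi t)-1|\ge1/\ell$. Their Fourier coefficients at $\xi$ are therefore at most $\ell e^{-R^{39}/2}$, and the lemma follows.
\end{proof}

By pigeonholing, one $W$ serves $\Theta_x$ for all $x$ in a set $\cX\subseteq\cX_j(W_*,m_*)$ with
\[
|\cX|\ge e^{-(j+1)R^{55}-R^{54}}N\ge e^{-R^{56}}N.
\]
From now on, ``free'' refers to this $W$. Choose $x_*\in\cX$ uniformly at random. The following objects depend on $x_*$ through $\Theta=\Theta_{x_*}$. Let $\beta_*=B_i(\Theta,W_*,m_*)$ and $\sigma_*=B_{i+1}(\Theta,W_*,Dm_*)$, and put
\[
\alpha=\max\Big(\big((1_A*\sigma_*)^{k-1}*\sigma_*\big)^{1/(k-1)},\,e^{-L}\Big),\qquad w=\frac{\alpha^k}\lambda,\qquad\mu=\frac{1_A}\alpha,\qquad f=w\mu.
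\]
Thus $\alpha$ measures the density of $A$ on a fibre, $w$ selects the dense fibres, and $\mu$ is $1_A$ normalised on each fibre. We have $\mu\le e^L$ and $w,f\le e^r$. Translation by an $\eta$-period of $\sigma_*$ changes $\alpha$ and $w$ by a factor $1+O(e^r\eta)$. The measure $\sigma_*$ is symmetric and is supported on $\eta$-periods of $\beta_*$, so \eqref{potential} gives
\begin{equation}\label{mass}
\E_{v\sim x_*+\beta_*}f(v)\ge\lambda^{-1}\big(\E_{v\sim x_*+\beta_*}(1_A*\sigma_*)^k(v)-\eta\big)\ge1-e^r\eta.
\end{equation}

Let $m$ be an element of $\mathcal M=m_*+3J\cdot[\Lambda^2]$, to be chosen in Section \ref{final}, and let $m'=m+2J$. Define
\begin{gather*}
\beta_1=B_{i+2}(\Theta,W,m),\qquad\beta_a=B_{i+1+a}(\Theta,W,m')\quad(a=2,3,4),\\
\sigma_a=B_{i+5+a}(\Theta,W,Dm')\quad(a=1,2,3).
\end{gather*}
Fact (B1) applies to any two members of the list $\beta_*,\beta_1,\dots,\beta_4,\sigma_1,\sigma_2,\sigma_3$, and to $\sigma_*$ paired with any $\sigma_a$. We use it without comment when shifting variables.

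A \emph{piece} is a triple $(x_*,x_0,y_0)$. In a random piece, $x_0\sim x_*+\beta_**\beta_1$ and $y_0\sim\beta_1$ are independent given $x_*$. Within a piece, $\E_x$ and $\E_y$ denote independent averages over
\[
x\sim\pi_0:=x_0+\beta_3,\qquad y\sim y_0+\beta_2.
\]
For $\iota=1,2$ let $\pi_\iota$ be the law of $x_0+\iota y$. The piece is \emph{spread} if the following hold.
\begin{enumerate}
\item[(S0)] For $\iota\in\{0,1,2\}$ and $\phi\in\{f,w\}$, we have $\int\phi\,d\pi_\iota\le1+5\eps$.
\item[(S1)] For $\iota\in\{1,2\}$, $\phi\in\{f,w\}$, $\gamma\in\{\beta_3,\frac12\cdot\beta_3,\beta_4\}$ and $a\colon\Z\to[0,e^R]$,
\[
\big\|\E_{v\sim\pi_\iota}a(v)\phi(v+\cdot)\big\|_{L^R(\gamma)}\le(1+5\eps)\int a\,d\pi_\iota+2e^{-R}.
\]
\item[(S2)] For $\iota\in\{0,1,2\}$, $\gamma\in\{\sigma_1,\sigma_3,\frac12\cdot\sigma_3\}$ and $a\colon\Z\to[0,e^k]$,
\[
\big\|\E_{v\sim\pi_\iota}w(v)a(v)\mu(v+\cdot)\big\|_{L^R(\gamma)}\le6\Big(\int wa\,d\pi_\iota\Big)^{1-1/k}+2e^{-R}.
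\]
\end{enumerate}

\begin{prop}\label{spread}
For every $m\in\mathcal M$, a random piece is spread with probability at least $1-\eta$.
\end{prop}

\begin{proof}
Let $z$ be the sum of $x_*$ and at most six conditionally independent samples from the measures above, some of which may be doubled. By (B2), for each $z_0$,
\begin{equation}\label{flat}
\mathbb P(z=z_0)\le e^{6R^{36}}/|\cX|.
\end{equation}
The pair $(W,m')$ is $(j+1)$-admissible. By the maximality of $j$, the set $\mathcal E=\cX_{j+1}(W,m')$ has size at most $e^{-R^{55}/2}|\cX|$. So $\mathbb P(z\in\mathcal E)\le\eta^4$. Let
\[
\mathcal E'=\mathcal E\cup\{1_{\mathcal E}*\sigma_**\sigma_*>\eta\}.
\]
By Markov's inequality, with probability at least $1-\eta$ we have $\pi_\iota(\mathcal E')\le\eta$ for $\iota=0,1,2$. We show that such a piece is spread.

Given $\Theta'$ with $|\Theta'|\le R^{13}$, put $\Theta''=\Theta\cup4^{i+20}\Theta'$ and
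\[
\beta'=B_{i+20}(\Theta'',W,m'),\qquad\sigma'=B_{i+21}(\Theta'',W,Dm'),\qquad\alpha'=1_A*\sigma'.
\]
By the definition of $\mathcal E$,
\begin{equation}\label{max}
\alpha'^k*\beta'\le(1+\eps)\lambda\quad\text{outside }\mathcal E.
\end{equation}
Since $1_A*\sigma_*=\alpha'*\sigma_*+O(\eta)$, Jensen's inequality gives $\alpha^k\le\alpha'^k*\sigma_**\sigma_*+2^{1-k}\lambda$. Hence $w*\beta'\le1+2\eps$ outside $\mathcal E'$. Averaging over shifts from $\sigma'$ gives $f*\beta'\approx\lambda^{-1}(\alpha'\alpha^{k-1})*\beta'$. By H\"older's inequality we conclude that
\begin{equation}\label{max2}
w*\beta'\le1+3\eps\quad\text{and}\quad f*\beta'\le1+3\eps\quad\text{outside }\mathcal E'.
\end{equation}
Integrating against $\pi_\iota$ proves (S0).

For (S1), apply Lemma \ref{sift} with $\gamma_1=\gamma$ and $\gamma'=\beta'$. For $\gamma_2,\gamma_3$ take the measures of depths $i+10,i+11$ with data $(\Theta,W,m')$. Every $u\in\mathcal U$ satisfies $\pi_\iota(\mathcal E'-u)\ll R^3\eta$, so \eqref{max2} gives (S1).

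For (S2), do the same with exponent $Dm'$ and $\gamma'=\sigma'$. Now $u\in\mathcal U$ is also an $O(R^3\eta)$-period of $\sigma_*$. Up to an error $O(\sqrt\eta)$, the average in Lemma \ref{sift} is
\[
\E_{v\sim\pi_\iota}w(v)a(v)\frac{\alpha'(v+u)}{\alpha(v)}\le\|a\|_\infty^{1/k}\Big(\int wa\,d\pi_\iota\Big)^{1-1/k}\Big(\lambda^{-1}\E_{v\sim\pi_\iota}\alpha'(v+u)^k\Big)^{1/k}.
\]
Here we used $w/\alpha=w^{1-1/k}\lambda^{-1/k}$ and H\"older's inequality. The last bracket is at most $2$ by \eqref{max}.
\end{proof}

\section{Counting on a piece}

Fix a piece and write $V(x,y)=w(x+y)w(x+2y)$. We begin with two consequences of spreadness. Part (ii) bounds grid norms in the sense of \cite{KLMe}. Its last assertion is a matrix form of Shkredov's argument \cite{Shk} relating large Fourier coefficients to higher additive energies.

\begin{lem}\label{moments}
On a spread piece the following hold.
\begin{enumerate}
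\item[(i)] For $\iota\in\{1,2\}$ and $a\colon\Z\to[0,e^k]$,
\[
\big\|\E_yV(x,y)a(x+\iota y)\big\|_{L^R(\pi_0)}\le2\int wa\,d\pi_\iota+3e^{-R}.
\]
\item[(ii)] Let $\gamma$ be one of $\sigma_1,\sigma_3,\frac12\cdot\sigma_3$, conditioned on a set of measure at least $e^{-R}$. Let $\iota\in\{0,1,2\}$, $\cB\subseteq\Z$ and $e^{-\sqrt R}\le\tau\le3$, with $\int_\cB w\,d\pi_\iota\le\tau$. Put $K=40\tau^{-1/k}$ and
\[
\Psi_t(u_1,\dots,u_t)=\tau^{-1}\E_{v\sim\pi_\iota}1_\cB(v)w(v)\mu(v+u_1)\cdots\mu(v+u_t).
\]
Then $\|\Psi_t\|_{L^r(\gamma^t)}\le K^t$ for $t\le L$. As an operator on $L^2(\gamma)$, the kernel $\Psi_2$ satisfies $\tr\Psi_2^{3/2}\ll K^3$.
\end{enumerate}
\end{lem}

\begin{proof}
For (i), write $x=x_0+u$ and replace $y$ by $y-u/\iota$. The integrand becomes $(wa)(x_0+y)w(x_0+2y-u)$ if $\iota=1$, and $(wa)(x_0+2y)w(x_0+y+u/2)$ if $\iota=2$. In both cases (S1) applies.

For (ii), conditioning increases an $L^R$ norm by a factor of at most $e$. So (S2) shows that the $L^r$ norm of $\Psi_t$ in the variable $u_t$ is at most $\frac K2(1+\Psi_{t-1})$. The first claim follows by induction from $\Psi_0\le1$.

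For the second claim, give $v$ the measure $\tau^{-1}1_\cB w\pi_\iota$, and let $\mathsf M$ be the operator with kernel $\mu(v+u)$. Then $\mathsf M^*\mathsf M=\Psi_2$. Let $S$ be the positive square root of this operator. With $\|\cdot\|_p$ denoting norms of kernels,
\[
\tr\Psi_2^{3/2}=\langle\mathsf M,\mathsf MS\rangle\le\|\mathsf M\|_{L/(L-1)}\|\mathsf MS\|_L\le eK\|\mathsf MS\|_L.
\]
Since $L$ is even, expanding the power and applying Cauchy--Schwarz gives
\[
\|\mathsf MS\|_L^L=\E_{u_1,\dots,u_L}\Psi_L(u_1,\dots,u_L)\,\E_u\prod_{t\le L}S(u_t,u)\le\|\Psi_L\|_2\|\Psi_2\|_L^{L/2}\le K^{2L}.\qedhere
\]
\end{proof}

By (S0) and $f\le e^r$, on a spread piece every function $H$ satisfies
\begin{equation}\label{holder}
|\E_xf(x)H(x)|\ll\|H\|_{L^r(\pi_0)}.
\end{equation}
The main term comes from the positivity argument of \cite{KM}.

\begin{lem}[Main term]\label{mainterm}
Suppose that the piece is spread and that $\bar f_\iota:=\int f\,d\pi_\iota\ge1-\sqrt\eps$ for $\iota=1,2$. Then $\|\E_yf(x+y)f(x+2y)-1\|_{L^r(\pi_0)}\ll\sqrt\eps$.
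\end{lem}

\begin{proof}
We may take $x=x_0+2u-v$ with $u\sim\beta_4$ and $v\sim\beta_3$, and replace $y$ by $y+v-u$. Put $f_\iota(y,u)=f(x_0+\iota y+u)-\bar f_\iota$. Then
\[
\E_yf(x+y)f(x+2y)\approx\bar f_1\bar f_2+\E_yf_1(y,u)f_2(y,v).
\]
Let $G_\iota(u,u')=\E_yf_\iota(y,u)f_\iota(y,u')$, where the variables have law $\beta_4$ for $\iota=1$ and $\beta_3$ for $\iota=2$. Expanding the $r$th power and applying Cauchy--Schwarz shows that the last term has $L^r$ norm at most $(\|G_1\|_r\|G_2\|_r)^{1/2}$.

By (S0) and (S1), $\|\bar f_\iota^2+G_\iota\|_R\le1+O(\eps)$. Every moment of $G_\iota$ is an average of squares, and so is nonnegative. With $n=\lceil r/\sqrt\eps\rceil$, the binomial theorem gives
\[
\binom nr\bar f_\iota^{\,2(n-r)}\,\E\,G_\iota^r\le(1+O(\eps))^n.
\]
Hence $\|G_\iota\|_r\ll\sqrt\eps$.
\end{proof}

In the rest of this section, $h=(h_x)$ is a family of real functions with free periods, such that $h_x$ depends only on $x$ modulo $W^{Dm'}$. We estimate
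\[
\cN(h)=\E_{x,y}f(x)f(x+y)f(x+2y)h_x(x+y^D).
\]

\begin{lem}[Large denominators]\label{large}
Let $P\le X\le Q$. Suppose that $\|h_x\|_{s_0}\le1$ and that all frequencies of $h_x$ have denominators in $(X,2X]$. On every piece, $|\cN(h)|\ll e^{3R^{36}}X^{-c_0}$. If $X\le X_2$, then $|\cN(h)|\ll e^{3r}X^{-c_0}$.
\end{lem}

\begin{proof}
The moduli of the Fourier coefficients of $h_x$ sum to at most $2X$. First let $X\le X_2$. Replace $(x,y)$ by $(x+2u-v,\,y+y'+v-u)$, where $y',u,v\sim B_{R^{18}}(\Theta,W,Dm')$. By (B1) this costs $O(1/X)$. For fixed $x,y$, each of the three factors $f$ omits one of the variables $y',u,v$. So the inner average is at most $e^{3r}$ times the box norm of the last factor. Expand the eighth power of this norm into products of eight characters, each product having period at most $(2X)^8$. Lemma \ref{equi} shows that the norm is at most $[h_x]+O(1/X)$. This is $O(X^{-c_0})$ by Corollary \ref{cor}(ii).

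For general $X$, first replace $\beta_2$ and $\beta_3$ by the uniform measures on their ambient progressions. The weight on $x$ is absorbed into the first factor. The weight on $y$ is a multiple of an average of characters, and $e(\xi y)=e(\xi(x+y))e(-\xi x)$ is absorbed into the first two factors. By (B2), the total cost is a factor $e^{2R^{36}}$. Now repeat the argument with $y',u,v$ uniform on $q'\cdot[M_0^{1/2}]$, where $q'$ is the modulus of $\sigma_1$.
\end{proof}

The next two lemmas remove the factor $e^{3r}$ when $X\le X_1$.

\begin{lem}[One denominator]\label{one}
Let the piece be spread, let $\ell\le2X_1$ be free, and let $\cB\subseteq\Z$. Suppose that $|h_x|\le1_\cB(x)$ and that all frequencies of $h_x$ have denominator $\ell$. Then
\[
|\cN(h)|\ll\ell^{-c_0/2}\tau,\qquad\text{where }\tau=\int_\cB w\,d\pi_0+\ell^{-2}.
\]
\end{lem}

\begin{proof}
\emph{Fourier expansion.} Shift $x$ by $s\sim\sigma_2$ and $y$ by $t\sim\sigma_1$. This leaves $h_x$ unchanged and changes $w$ negligibly. We may also replace $\sigma_1(t)$ by $(\sigma_1(t+s)\sigma_1(t+s/2))^{1/2}$. Thus
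\[
\cN(h)\approx\E_{x,y}w(x)V(x,y)\sum_{s,t}\phi_0(s)\phi_1(s+t)\phi_2(s+2t)h_x(x+s+(y+t)^D),
\]
where $\phi_0(n)=\mu(x+n)\sigma_2(n)$ and $\phi_\iota(n)=\mu(x+\iota y+n)\sigma_1(n/\iota)^{1/2}$ for $\iota=1,2$. Let $\widehat\phi(\xi;a)$ denote the Fourier transform of $\phi1_{a+\ell\Z}$. The inner sum equals
\[
\int_\T\sum_{a,b\in\Z/\ell\Z}\widehat{\phi_0}(\xi;a)\widehat{\phi_1}(-2\xi;a+b)\widehat{\phi_2}(\xi;a+2b)h_x(x+a+(y+b)^D)\,d\xi.
\]
With $v=x+\iota y$, put
\[
p_x(\xi)=\Big(\ell\sum_a|\widehat{\phi_0}(\xi;a)|^2\Big)^{1/2},\qquad\omega_{\iota,v}(\xi)=\sum_a|\widehat{\phi_\iota}(2\xi/\iota;a)|^2.
\]
Then $p_x\le2e^L$ and $\int\omega_{\iota,v}\le e^{2L}$. By Corollary \ref{cor}(iii), the inner sum is
\[
\ll\ell^{-c_0}\int_\T p_x\,(\omega_{1,x+y}\,\omega_{2,x+2y})^{1/2}\,d\xi.
\]
Since $\tau^{-1/k}\le\ell^{2/k}$, it suffices to prove for $\iota=1,2$ that
\begin{equation}\label{cubes}
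\E_{x,y}1_\cB(x)w(x)V(x,y)\int_\T p_x(\xi)\,\omega_{\iota,x+\iota y}(\xi)\,d\xi\ll\tau^{1-1/k}.
\end{equation}

\emph{An operator majorant.} Let $\gamma=\sigma_3|\ell\Z$, and let $e_\xi\in L^2(\gamma)$ be the unit vector $u\mapsto e(\xi u)$. Let $\Omega_x$ be the positive operator on $L^2(\gamma)$ with kernel $\E_{s\sim\sigma_2}\mu(x+s+u)\mu(x+s+u')$. The functions $1_{a+\ell\Z}(s)e(-\xi s)$ are orthogonal in $L^2(\sigma_2)$, with squared norms $\approx1/\ell$. Apply Bessel's inequality to them and shift $s$ by $u$. For a unit vector $\psi$ we get, up to a negligible error,
\[
\langle\Omega_x\psi,\psi\rangle=\E_{s\sim\sigma_2}|\E_{u\sim\gamma}\mu(x+s+u)\psi(u)|^2\ge p_x(\xi)^2|\langle\psi,e_\xi\rangle|^2.
\]
The square root is operator monotone. Hence, again up to a negligible error,
\[
p_x(\xi)\le\widetilde p_x(\xi):=\langle\Omega_x^{1/2}e_\xi,e_\xi\rangle\le e^L.
\]

\emph{Reduction to few frequencies.} Let $\Sigma=\{\xi:\E_xp_x(\xi)^2\ge e^{-L^6}\}$. The law of $(x,x+\iota y)$ is within $\eta$ of $\pi_0\times\pi_\iota$. So the frequencies outside $\Sigma$ contribute $O(e^{3r+2L-L^6/2})=O(\ell^{-2})$ to \eqref{cubes}.

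By Parseval, $p_x(\xi)^2=\sum_{b\bmod\ell}|\widehat{\phi_0}(\xi+b/\ell)|^2$. So every $\xi\in\Sigma$ is congruent modulo $1/\ell$ to a point of
\[
\Sigma'=\{\xi:\E_x|\widehat{\phi_0}(\xi)|^2\ge e^{-2L^6}\}.
\]
Choose points $\xi_1,\xi_2,\ldots\in\Sigma'$ for as long as possible, subject to $|\widehat{\sigma_2}|\le e^{-3L^6}$ at their pairwise differences. If we reached $n=\lceil e^{3L^6}\rceil$ points, the Gram matrix of their characters in $L^2(\sigma_2)$ would have norm at most $2$. This would give $ne^{-2L^6}\le2e^{2L}$, which is false. So $\Sigma$ splits into at most $e^{3L^6}$ sets $\Sigma_b$, such that $e_\xi\approx e_{\xi_b}$ on $\supp\gamma$ for $\xi\in\Sigma_b$. In particular, $\widetilde p_x(\xi)\approx\widetilde p_x(\xi_b)$ on $\Sigma_b$.

\emph{Separation of $x$ from $v$.} For each $b$, apply Lemma \ref{moments}(i) with $a(v)=\int_{\Sigma_b}\omega_{\iota,v}$, and use H\"older's inequality in $x$. The function $\chi(x)=1_\cB(x)w(x)\widetilde p_x(\xi_b)$ is at most $e^R$, so $\|\chi\|_{R/(R-1)}\ll\|\chi\|_1+e^{-R}$. Summing over $b$, the contribution of $\Sigma$ to \eqref{cubes} is at most a negligible term plus a constant times
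\[
\int_\T\big(\E_x1_\cB(x)w(x)\widetilde p_x(\xi)\big)\big(\E_{v\sim\pi_\iota}w(v)\omega_{\iota,v}(\xi)\big)\,d\xi=\tr(\mathsf A\mathsf B).
\]
Here $\mathsf A=\E_x1_\cB(x)w(x)\Omega_x^{1/2}$, and $\mathsf B$ is the positive operator with kernel
\[
\int_\T e(\xi(u-u'))\,\E_{v\sim\pi_\iota}w(v)\omega_{\iota,v}(\xi)\,d\xi\approx\E_{v\sim\pi_\iota}w(v)\mu(v+\iota u/2)\mu(v+\iota u'/2).
\]
The approximation uses that $u-u'\in2\ell\Z$. The kernel on the right is $2\Psi_2'$, where $\Psi_2'$ is as in Lemma \ref{moments}(ii) with the set $\Z$ and mass parameter $2$.

Let $\Psi_2$ be the kernel from that lemma for $\pi_0$, $\cB$ and $\tau$. It differs negligibly from $\tau^{-1}\E_x1_\cB w\,\Omega_x$. By operator concavity of the square root, $\mathsf A$ is at most $\tau\Psi_2^{1/2}$ plus a negligible multiple of the identity. Also $\tr\mathsf B\le2e^{2L}$. H\"older's inequality for Schatten norms now gives, up to a negligible error,
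\[
\tr(\mathsf A\mathsf B)\le2\tau\big(\tr\Psi_2^{3/2}\big)^{1/3}\big(\tr\Psi_2'^{\,3/2}\big)^{2/3}\ll\tau^{1-1/k}.\qedhere
\]
\end{proof}

Put $c_1=c_0/8$.

\begin{lem}[Many denominators]\label{many}
There is $c_2=c_2(D)>0$ such that the following holds. Let the piece be spread, let $P\le X\le X_1$, and put $d=\lceil\log(2X)/\log P\rceil$. Suppose that $h_x=\sum_{X<\ell\le2X}h_{x,\ell}$, where the frequencies of $h_{x,\ell}$ have denominator $\ell$. Suppose also that
\[
\|h_{x,\ell}\|_2\le X^{-c_1},\qquad\|h_x(z_U,\cdot)\|_{s_0}\le1\quad\text{whenever }|U|\le4d.
\]
Then $|\cN(h)|\ll X^{-c_2}$.
\end{lem}

\begin{proof}
By \eqref{holder}, it suffices to bound the $L^r(\pi_0)$ norm of
\[
H(x)=\E_yf(x+y)f(x+2y)h_x(x+y^D).
\]

\emph{Sifting.} Replace $(x,y)$ by $(x+2u-v,\,y+v-u)$ with $u,v\sim\sigma_1$, and expand the $r$th power. Put
\[
\phi_x(y,u,v)=h_x\big(x+2u-v+(y+v-u)^D\big).
\]
Write $\mathbf E$ for the average over $x,y_1,\dots,y_r$ with the weight $\prod_{b\le r}V(x,y_b)$. Then
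\[
\|H\|_r^r\approx\mathbf E\sum_{u,v}\nu^1(u)\nu^2(v)\Phi(u,v),
\]
where
\[
\nu^\iota(u)=\sigma_1(u)\prod_{b\le r}\mu(x+\iota y_b+u),\qquad\Phi(u,v)=\prod_{b\le r}\phi_x(y_b,u,v).
\]
The frequencies of $\Phi$ in either variable have free denominators at most $Y=(2X)^r$. So the inner sum equals the average of $\nu^1_{\le Y}(u)\nu^2_{\le Y}(v)\Phi(u,v)$ over a common period. Its modulus is at most
\begin{equation}\label{three}
\|\nu^1_{\le Y}\|_2\,\|\nu^2_{\le Y}\|_2\,\|\Phi\|_\Box.
\end{equation}

\emph{The sifted measures.} Lemma \ref{moments}(i) gives $\mathbf E1\le C^r$. Let $K_\iota$ be the maximum of $\ell\,\nu^\iota(E)$ over the classes $E$ of free modulus $\ell\le Y$, and let $t=\lceil1/\kappa\rceil$. There are at most $Y^2$ such classes, and $1/2\le\ell\,\sigma_1(E)\le2$ by Lemma \ref{equi}. Therefore
\[
\mathbf EK_\iota^t\le2^tY^2\max_E\E_{u_1,\dots,u_t\sim\sigma_1|E}\,\E_x\Big(\E_yV(x,y)\prod_{a\le t}\mu(x+\iota y+u_a)\Big)^r\le Y^2C^{tr}.
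\]
In the last step we used Lemma \ref{moments}(i) and then Lemma \ref{moments}(ii). By (B2), Lemma \ref{level} applies to $\nu^\iota$ and gives $\|\nu^\iota_{\le Y}\|_2\le(1+K_\iota)Y^\kappa$. Hence
\begin{equation}\label{sifted}
\mathbf E\|\nu^\iota_{\le Y}\|_2^4\le C^rY^{12\kappa}.
\end{equation}

\emph{The kernel.} Let $\Gamma_x(u_0,u_1,v_0,v_1)$ be the average of
\[
\prod_{a,b\in\{0,1\}}\phi_x(y,u_a,v_b)
\]
as $y$ runs over a period. If instead we average this product with $\E_yV(x,y)$, the result is $\approx\Gamma_x\cdot\E_yV(x,y)$. To see this, shift $y$ by a sample from $\sigma_1$, which changes $V$ negligibly, and use Lemma \ref{equi}. Expanding the box norm, we get, up to a negligible error,
\begin{equation}\label{kernel}
\mathbf E\|\Phi\|_\Box^4\le C^r\max_x\|\Gamma_x\|_r^r.
\end{equation}

Group the four variables of $\Gamma_x$ prime by prime. Then $\Gamma_x$ has degree at most $4d$. Fix its variables at a set $U$ of at most $4d$ primes. We use Minkowski's inequality in $y_U$, and the Gowers--Cauchy--Schwarz inequality at the other primes. Three of the four resulting box norms may be bounded by $1$. So the $L^2$ norm of the restriction of $\Gamma_x$ is at most
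\begin{equation}\label{restricted}
\E_{y_U}\big[h_x(z_U,\cdot)\big],\qquad z_U=a_U+(y_U+b_U)^D,
\end{equation}
for some fixed $a_U,b_U$.

Let $Z$ be the set of $z_U$ for which $h_x(z_U,\cdot)$ has a Fourier coefficient larger than $X^{-c_1/4}$ at a denominator at most $X^{c_1/4}$. At most $2^{5d}X^{c_1/4}$ values of $\ell$ contribute to these coefficients. By Parseval and Markov's inequality, $Z$ has measure at most
\[
X^{c_1/2}\cdot2^{5d}X^{c_1/4}\cdot X^{-2c_1}\le X^{-c_1}.
\]
For $p\nmid D$, the density of the law of $y^D$ on $\Z_p$ is at most $Dp^{n(D-1)}$ where the valuation of $y$ is $n$. This density is therefore bounded in $L^{1+1/D}$, uniformly in $p$. By H\"older's inequality, $z_U\in Z$ with probability at most $C^dX^{-c_1/(D+1)}$ in \eqref{restricted}. Outside $Z$, Corollary \ref{cor}(ii) gives $[h_x(z_U,\cdot)]\ll X^{-c_0c_1/4}$. Lemma \ref{hyper} now yields
\[
\|\Gamma_x\|_r\ll X^{\kappa-c'},\qquad c'=c_0c_1/(D+1).
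\]
Combining this with \eqref{three}, \eqref{sifted}, \eqref{kernel} and H\"older's inequality gives $\|H\|_r\ll X^{7\kappa-c'/4}$. We take $c_2=c'/8$.
\end{proof}

\section{Proof of the main theorem}\label{final}

We show that a set satisfying \eqref{assume} contains a configuration with $y\ge1$. This implies Theorem \ref{main}. Indeed, $\log M_0$ is at most a fixed power of $L$. So the largest even $L$ with $M_0^{D+1}\le N$ is at least $(\log N)^c$ when $N$ is large.

We write $\E_{\mathrm{pc}}$ for the average over a random piece.

\subsection{Choice of the scale}
Let $\ff(z)=\E_{x_*}f(z)\beta_*(z-x_*)$. This measure does not depend on $m$. For each $m\in\mathcal M$ and each $\iota$, it is within a negligible $\ell^1$ distance of $\E_{\mathrm{pc}}f\pi_\iota$. By \eqref{mass} and Proposition \ref{spread}, its mass is $1+O(\eps)$. It is supported on $[-N,2N]$, and $\ff\le e^{\Lambda/2}/N$ by \eqref{flat}.

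Let $\mathcal F_t$ be the partition of $\Z$ obtained by intersecting the classes modulo $W^t$ with the dyadic intervals of length $2^{-t}(\rho^{i+2}M_0)^D$. Let $\ff_t$ be the function obtained by averaging $\ff$ over each atom. The entropy $\sum_z\ff_t\log(N\ff_t)$ increases with $t$ and lies between $-O(1)$ and $\Lambda$. By Pinsker's inequality, all but $O(\Lambda/\eps^2)$ values $m\in\mathcal M$ satisfy
\begin{equation}\label{entropy}
\|\ff_{Dm+J}-\ff_{Dm-J}\|_{\ell^1}\le\eps.
\end{equation}

Let $\Delta(m)$ be the density of $B_{i+2}(\Theta,W,m)$. Call $x_*$ \emph{stable} for $m$ if $\Delta(m+J)\le12\Delta(m)$. By Lemma \ref{bohr}(iii), the density at least doubles from an unstable $m\in\mathcal M$ to any later element of $\mathcal M$. So each $x_*$ is unstable for $O(R^{36})$ values of $m$. As $|\mathcal M|=\Lambda^2$, we can fix $m\in\mathcal M$ such that \eqref{entropy} holds and $x_*$ is stable with probability at least $1-\eps$.

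Let $q=4^{i+2}W^m$ and $M=\rho^{i+2}2^{-m}M_0$ be the modulus and the length of $\beta_1$. The atoms of $\mathcal F_{Dm+J}$ are called \emph{fine}, and those of $\mathcal F_{Dm-J}$ \emph{coarse}. Their intervals have lengths $2^{-J}M^D$ and $2^JM^D$ respectively.

\subsection{The last function}
Given a piece, call $x$ \emph{regular} if
\begin{enumerate}
\item[(a)] $\mu*\sigma_1(x)\ge\eps$;
\item[(b)] $x+\supp\sigma_1$ lies in one fine atom;
\item[(c)] $\E_{s\sim\sigma_1|E}\,\mu(x+s)\le200$ for every class $E$ of free modulus at most $e^{L/\kappa}$.
\end{enumerate}
Define a measure supported on $A$ by
\[
\ff'(z)=\E_{\mathrm{pc}}\E_x1_{x\text{ regular}}\,w(x)\sigma_1(z-x)\mu(z).
\]
Without the indicator, this would be within a negligible $\ell^1$ distance of $\ff$. Condition (a) removes mass $O(\eps)$, by (S0). Condition (b) removes negligible mass, by \eqref{flat}. On a spread piece, the set $\cB$ where (c) fails for a given $E$ satisfies $\int_\cB w\,d\pi_0\le e^{-k}$, since otherwise Lemma \ref{moments}(ii) with $t=1$ would give $200\le40e$. So (c) removes mass $O(e^{L+2L/\kappa-k})$. Altogether $\|\ff-\ff'\|_{\ell^1}\ll\eps$. Also $\ff'\le e^{\Lambda/2}/N$ by \eqref{flat}.

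Let $G$ be the union of the fine atoms on which $\ff'$ has average at least $\eps/N$. Then
\begin{equation}\label{G}
\ff(G^c)\ll\eps.
\end{equation}
On each atom of $G$, let $g$ be $\ff'$ divided by its average on that atom. Put $g=0$ outside $G$. Then $g$ is supported on $A$, and $0\le g\le e^\Lambda$.

For a fine atom $\mathfrak a$, let $\nu^{\mathfrak a}=g1_{\mathfrak a}/|\mathfrak a|$. If $\mathfrak a\subseteq G$, this is a mixture of probability measures proportional to $\sigma_1(\cdot-x)\mu$ with $x$ regular. We claim that $\ell\,\nu^{\mathfrak a}(E)\ll\eps^{-1}\ell^\kappa$ for every class $E$ of free modulus $\ell\le2Q$. For $\ell\le e^{L/\kappa}$ this follows from (a), (c) and Lemma \ref{equi}. For $e^{L/\kappa}<\ell\le X_2$, use $\mu\le e^L$ in place of (c). For $\ell>X_2$, also use (B2) in place of Lemma \ref{equi}.

Lemma \ref{level} therefore gives, for $P\le X\le Q$,
\begin{equation}\label{global}
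\|\nu^{\mathfrak a}_{\mathcal L}(z_U,\cdot)\|_\Lambda\le X^{3\kappa}\qquad\text{if }\mathcal L\subseteq[2X]\text{ and }|U|\le4\lceil\log(2X)/\log P\rceil.
\end{equation}
Let $\widetilde g$ be the function equal to $\nu^{\mathfrak a}_{\le Q}$ on each fine atom $\mathfrak a$. Note that $|\widetilde g|\le Q^2$. Put
\[
\mathcal S(F)=\E_{\mathrm{pc}}\E_{x,y}1_{y>0}\,f(x)f(x+y)f(x+2y)F(x+y^D).
\]
Both $f$ and $g$ are supported on $A$, so it suffices to prove $\mathcal S(g)>0$.

\subsection{Removal of the minor arcs}
Let $F=g-\widetilde g$. We show that $|\mathcal S(F)|\le\eps$. Put $M'=4\lceil M/q\rceil$, and for $v\in\Z$ define
\[
\Xi(v)=\sup\Big|\E_{b,c,n\in[M']}F_0(b,c)F_1(b+n,c)F_2(b,c+n)F\big(v+q(b+2c-\tfrac32M')+q^Dn^D\big)\Big|,
\]
where the supremum is over $1$-bounded $F_0,F_1,F_2$.

In the definition of $\mathcal S$, write $x=v+qa$, where $qa$ is the sample from $\beta_1$ in $x_0$. Condition on $x_*$ and $v$. We have $|a|\le M'/4$, and each such $a$ has $\gg M'$ representations as $b+2c-\frac32M'$. The law of $y$ is $\beta_1*\beta_2$. It is positive definite, and so equals $O(e^{R^{36}}/M')$ times an average of characters. Absorbing the weights as in Lemma \ref{large}, we see that the conditional average is $O(e^{3R^{36}}\Xi(v))$. Since $q^DM'^D\le N$, it follows from \eqref{flat} that
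\begin{equation}\label{Xi}
|\mathcal S(F)|\le e^\Lambda\max_v\E_{z\in[M'^D]}\Xi(v+q^Dz).
\end{equation}

The last average equals $T(F_0,\dots,F_3)$ at scale $M'$, for some $1$-bounded $F_0,F_1,F_2$ on $\Z^3$ and
\[
F_3(b,c,z)=F\big(v+q(b+2c-\tfrac32M')+q^Dz\big).
\]
Fix $b$ and $c$. As $z$ runs over $[2M'^D]$, the argument of $F$ runs over a class modulo $q^D$ in an interval of length $\asymp M^D$. This set is covered by fine atoms of total size $O(M'^D)$. Each fine atom is a progression of length at least $M_0$, with difference coprime to all free integers. So \eqref{global} shows that $F_3$ has normalised $L^{s_0}$ norm $O(Q^{3\kappa})$.

Now let $z$ run over a progression of difference $t$. If $t>Q$, the sum of $F_3$ is $O(Q^{3\kappa-1/2}M'^D)$ by Cauchy--Schwarz. If $t\le Q$, write $t=t'\ell$, where $\ell$ is free and $t'$ divides a power of $W$. Then $q^Dt'\mid W^{Dm+J}$. Apart from $O(2^{-J}M'^D)$ points near its ends, the image of the progression is a union of sets $\mathfrak a\cap E$, with $\mathfrak a$ a fine atom and $E$ a class modulo $\ell$. On each such set, the frequencies of $\widetilde g$ with denominator dividing $\ell$ reproduce the sum of $g$ up to $O(Q)$. The other frequencies contribute $O(Q^3)$ in total.

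Hence $\|F_3\|_{\AP}\ll Q^{3\kappa-1/2}$. Corollary \ref{cor}(i) and \eqref{Xi} give $|\mathcal S(F)|\ll e^\Lambda Q^{3\kappa-c_0/2}$, which is less than $\eps$.

\subsection{The major arcs}
Call a piece \emph{interior} if $|y_0|>2^{-J}M$ and $x_0+y_0^D$ is at distance at least $2^{-3J/2}M^D$ from the endpoints of the fine intervals. By (B2), a piece fails to be interior with probability at most $e^\Lambda2^{-J/2}$. Such pieces contribute negligibly to $\mathcal S(\widetilde g)$.

Within a piece, $y^D-y_0^D$ is divisible by $W^{Dm+2J}$ and has size $O(2^{-2J}M^D)$. So on an interior piece, $y$ has the sign of $y_0$, and $x+y^D$ lies in the fine atom $\mathfrak a(x)$ containing $x+y_0^D$. That atom depends only on $x$ modulo $W^{Dm'}$. Every free integer other than $1$ exceeds $P$, so
\[
\widetilde g(x+y^D)=1_G(x+y_0^D)+\sum_Xh^X_x(x+y^D).
\]
Here $X$ runs over $P,2P,4P,\dots$ up to $Q$, and $h^X_x$ is the sum of $\nu^{\mathfrak a(x)}_\ell$ over the free $\ell$ with $X<\ell\le\min(2X,Q)$.

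Suppose that the piece is spread and $X\le X_1$. Call $\ell$ \emph{heavy} for $x$ if $\|\nu^{\mathfrak a(x)}_\ell\|_2>X^{-c_1}$. By \eqref{global}, each $x$ has at most $X^{2c_1+6\kappa}$ heavy $\ell$ in $(X,2X]$. Taking $U$ to be the set of primes dividing $\ell$ in \eqref{global} gives $\|\nu^{\mathfrak a(x)}_\ell\|_\infty\le X^{3\kappa}$. Apply Lemma \ref{one} for each $\ell$, with $\cB$ the set of $x$ for which $\ell$ is heavy. Apply Lemma \ref{many} to the sum of the remaining terms, divided by $X^{3\kappa}$. We obtain
\[
|\cN(h^X)|\ll X^{9\kappa+2c_1-c_0/2}+X^{3\kappa-c_2}\ll X^{-c_0/8}+X^{-c_2/2}.
\]
For $X>X_1$, Lemma \ref{large} and \eqref{global} give $|\cN(h^X)|\ll X^{-c_0/2}$. So $\sum_X|\cN(h^X)|\le\eps$ on spread interior pieces. On the other interior pieces the sum is $O(e^{3r})$ by Lemma \ref{large}, and these pieces have probability at most $\eta$.

It remains to treat the term $1_G$. For $\iota=1,2$, the quantity $\int f\,d\pi_\iota$ has mean at least $1-\eps$ by \eqref{mass}, and is at most $1+5\eps$ on spread pieces. So the hypotheses of Lemma \ref{mainterm} hold with probability $1-O(\sqrt\eps)$. That lemma, \eqref{holder} and positivity give
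\begin{equation}\label{lower}
\mathcal S(\widetilde g)\ge\E_{\mathrm{pc}}1_{y_0>0}\,\E_xf(x)1_G(x+y_0^D)-O(\sqrt\eps).
\end{equation}
Given $x_*$, the variable $y_0$ is symmetric and independent of $x$. Without the factor $1_G$, the average in \eqref{lower} would therefore be at least $1/2-\eps$. We finish by showing that
\begin{equation}\label{bad}
\E_{\mathrm{pc}}\E_xf(x)1_{G^c}(x+y_0^D)\ll\eps.
\end{equation}

By (S0), the unstable $x_*$ contribute $O(\eps)$. Split the ambient progression of $\beta_1$ into $O((2W)^J)$ sets $I$, each the intersection of a class modulo $qW^J$ with an interval of length $2^{-J}M$. If $x_*$ is stable, Lemma \ref{bohr}(iii) gives $\beta_1(I)\ll(2W)^{-J}$. Let $Z_I$ be the union of the fine atoms $\mathfrak a$ for which $\mathfrak a+y_0^D$ meets $G^c$ for some $y_0\in I$. The left side of \eqref{bad} is then $O(\eps+\max_I\ff(Z_I))$.

As $y_0$ runs over $I$, the number $y_0^D$ is fixed modulo $W^{Dm+J}$ and varies by $O(2^{-J}M^D)$. It is divisible by $W^{Dm}$ and has modulus at most $M^D$. So the density of $Z_I$ in any coarse atom is at most a constant times the density of $G^c$ there, plus $O(2^{-J})$. Using \eqref{entropy} twice and then \eqref{G}, we get
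\[
\ff(Z_I)\le\eps+\ff_{Dm-J}(Z_I)\ll\eps+\ff_{Dm-J}(G^c)\ll\eps+\ff(G^c)\ll\eps.
\]
This proves \eqref{bad}. Hence $\mathcal S(g)\ge1/2-O(\sqrt\eps)>0$, and Theorem \ref{main} follows.\qed

\end{document}
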